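# A uniform Tits alternative for $\mathrm{Out}(F_n)$ and for groups of algebraic transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Free subgroups of groups of algebraic transformations are studied from a quantitative standpoint. It is shown that a subset of $\mathrm{Out}(F_n)$ either generates a virtually abelian group or yields two free generators of length bounded in terms of $n$ alone. This settles the problem of uniform exponential growth for subgroups of $\mathrm{Out}(F_n)$. Related uniform statements are obtained for automorphisms of arbitrary complex varieties and for Cremona groups of every rank.

## 1. Introduction

The background of this paper is Tits's theorem that a finitely generated linear group is virtually solvable or contains a non-abelian free group [T]. The theorem does not say how long the free generators must be. Eskin, Mozes and Oh proved uniform exponential growth in characteristic zero [EMO]. Breuillard and Gelander then bounded the length of free generators independently of the generating set [BG], and Breuillard bounded it in terms of the size of the matrices [Br].

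The corresponding statement for mapping class groups is due to Mangahas [Ma]. For $\mathrm{Out}(F_n)$, the alternative is a theorem of Bestvina, Feighn and Handel [BFH1]. Quantitative results were available in special cases, such as the whole group [AAS] and groups generated by Dehn twists [Be]; see also [KLN]. To our knowledge, it has remained open whether every finitely generated subgroup of exponential growth has uniform exponential growth.

In what follows, sets denoted by $S$ or $S_i$ are symmetric and contain the identity. A *free pair* is a basis of a free group of rank two.

**Theorem A.** *For every $n$ there is $N$ with the following property. If $S\subset \mathrm{Out}(F_n)$ does not generate a virtually abelian group, then $S^N$ contains a free pair.*

**Remark.** For such a set, $|S^k|\ge 3^{\lfloor k/N\rfloor}$. The lower bound on the growth rate is thus the same for all subgroups and all generating sets.

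We obtain Theorem A from the action on a character variety, by means of a general result.

**Theorem B.** *Let $\Gamma$ be a finitely generated group of automorphisms of an irreducible complex algebraic variety. There is $N$ such that, for every $S\subset\Gamma$, either $\langle S\rangle$ is virtually solvable or $S^N$ contains a free pair.*

This applies, for instance, to polynomial automorphisms of $\mathbb C^n$. For the qualitative alternative in dimension two, see [La] and, for birational maps, [Ca]. Our result on birational maps has a constant depending only on the dimension.

**Theorem C.** *For every $n$ there is $N$ with the following property. Let $X$ be a rationally connected complex variety of dimension $n$, for example $\mathbb P^n$. If $f,g\in\mathrm{Bir}(X)$ satisfy no non-trivial relation of length at most $N$, then two words of length at most $N$ in $f,g$ form a free pair.*

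**Remark.** We do not prove that the constant of Theorem B is independent of $\Gamma$, nor that the hypothesis of Theorem C can be weakened to the failure of virtual solvability.

The proof has parallels with the work of Rebelo and Reis on subgroups of $\mathrm{Diff}(\mathbb C^2,0)$ with discrete orbits [RR], which builds on Ghys [Gh] and was extended by Ribón [Ri]. They first treat hyperbolic elements with transverse invariant manifolds. What remains is brought close to the identity by rescaling, and discreteness then forces iterated commutators to vanish. Finally, infinitesimal generators and the Campbell–Hausdorff formula turn this finite amount of vanishing into solvability.

We adapt their third step, and our first two steps resemble theirs, with the action on nef divisors in place of the derivative at a fixed point. Transverse hyperbolic elements give free pairs through an open condition. In their absence, rescaling along an invariant flag gives an almost invariant divisor. Discreteness is then supplied by Birkar's boundedness theorems [Bi1], [Bi2], [Bi3].

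Several other debts should be recorded. The search for transverse elements adapts arguments of Tits and Furstenberg. Lemma 3 is a version for words of Xie's recursive inequalities [X]; see also [Hu] for iterates of one map. Characters of invariant flags go back to [DS]. Lemma 7 is modelled on the boundedness of rationally connected Calabi–Yau pairs in [Bi3]. The $p$-adic method is that of [BL] and [CX].

Section 2 deduces Theorems A and B from a statement on ultraproducts, Proposition 1, and carries out the third step above. Sections 3 and 4 carry out the first two steps. Section 4 is the most technical, and only its Proposition 4 is needed afterwards. Section 5 proves Proposition 1 and Theorem C.

## 2. Theorems A and B

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$, to which "almost all" refers. Ultraproducts are written $\prod_\omega$, and ultrapowers $(\cdot)^\omega$. Recall that the class of virtually solvable groups is closed under extensions.

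**Definition 1.** A group is *strongly non-solvable* if it is not virtually solvable, and every subgroup that is not virtually solvable contains a finitely generated subgroup that is not virtually solvable.

Non-abelian free groups are examples. The property passes to every subgroup that is not virtually solvable, hence to subgroups of finite index and to kernels of characters. If $G$ has it and $G'$ is normal in $G$, then $G'$ or $G/G'$ has it.

**Proposition 1.** *Let $X_i$ be irreducible complex varieties that are either all equal, or all rationally connected of the same dimension. Every strongly non-solvable subgroup of $\prod_\omega\mathrm{Bir}(X_i)$ contains elements $(u_i),(v_i)$ such that $u_i,v_i$ is a free pair for almost all $i$.*

Such elements will be called a *stable free pair*. To apply the proposition, we must know that non-solvability survives in the ultraproduct.

Let $p\geq3$ be prime and let $R=\mathbb Z_p\langle x_1,\dots,x_n\rangle$ be the ring of power series whose coefficients tend to $0$. Denote by $\mathcal G$ the group of $\mathbb Z_p$-algebra automorphisms $g$ of $R$ with $(g-1)R\subset pR$.

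**Proposition 2.** *Let $S_i\subset\mathcal G$, and let $G\subset\mathcal G^\omega$ be generated by $\prod_\omega S_i$. If $G$ is virtually solvable, then $\langle S_i\rangle$ is solvable of derived length at most $2n$ for almost all $i$.*

In particular, finitely generated virtually solvable subgroups of $\mathcal G^\omega$ have derived length at most $2n$. So every subgroup of $\mathcal G^\omega$ that is not virtually solvable is strongly non-solvable. We first derive the two theorems from these propositions.

*Proof of Theorem B.* The variety, a smooth point $x$, and the group $\Gamma$ are defined over a finitely generated ring, with the variety smooth along $x$. By the Lech–Cassels theorem, this ring embeds in some $\mathbb Z_p$ with $p\ge3$. A subgroup $\Gamma_0$ of finite index $d$ fixes $x$ modulo $p^2$ and acts trivially on its tangent space modulo $p$. In formal coordinates at $x$, the rescaling $g(z)\mapsto p^{-1}g(pz)$ embeds $\Gamma_0$ in $\mathcal G$.

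Suppose there are sets $S_i\subset\Gamma$ such that $\langle S_i\rangle$ is not virtually solvable and $S_i^i$ contains no free pair. By Schreier's lemma, $T_i=S_i^{2d}\cap\Gamma_0$ generates $\langle S_i\rangle\cap\Gamma_0$, which is not solvable. By Proposition 2, the group generated by $\prod_\omega T_i$ is strongly non-solvable. Proposition 1 gives a fixed $k$ such that $T_i^k$ contains a free pair for almost all $i$. This is a contradiction. ∎

*Proof of Theorem A.* The group $\mathrm{Out}(F_n)$ is finitely generated. For $n\ge3$ it acts faithfully on the irreducible variety $\mathrm{SL}_2(\mathbb C)^n/\!/\mathrm{SL}_2(\mathbb C)$ [Ho], and for $n\le2$ it is linear. Its virtually solvable subgroups are virtually abelian [BFH2]. Theorem B now applies. ∎

*Proof of Proposition 2.* For $g\in\mathcal G$, the series $\log g$ converges in operator norm to a derivation of $R$ of norm at most $1/p$. The exponential and Campbell–Hausdorff series converge on such derivations.

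Put $K=\mathrm{Frac}\,R$ and $\mathfrak w=\bigoplus_j K^\omega\partial_j$. Call a subset of $\mathfrak w$ *closed* if it is the solution space of a system of homogeneous linear differential equations with coefficients in $K^\omega$. Three properties will be used.

- The ring $K^\omega[\partial_1,\dots,\partial_n]$ is left Noetherian, so finitely many equations suffice. A closed set is therefore an ultraproduct of solution spaces over $K$. These are stable under norm limits of derivations of $R[1/p]$.
- By the chain rule, $\mathcal G^\omega$ permutes the closed sets.
- If $\mathfrak c$ is closed and $[\mathfrak a,\mathfrak b]\subset\mathfrak c$, the same inclusion holds for the closures of $\mathfrak a$ and $\mathfrak b$. Indeed, bracketing with a fixed vector field is a differential operator.

Let $G_0$ be a solvable normal subgroup of $G$ of finite index $m$. Let $\mathfrak h_k=\prod_\omega\mathfrak h_{k,i}$ be the closure of $\log G_0^{(k)}$. These spaces are $G$-invariant and decreasing, and they vanish for large $k$.

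*Claim.* $[\mathfrak h_k,\mathfrak h_k]\subset\mathfrak h_{k+1}$.

By descending induction, we may assume that $\mathfrak h_{k+1}$ is a Lie algebra. By the Campbell–Hausdorff formula, $H_i=\{g\in\mathcal G:\log g\in\mathfrak h_{k+1,i}\}$ is then a group for almost all $i$. Let $a,b\in G_0^{(k)}$. For almost all $i$, the elements $a_i,b_i$ normalize $H_i$ and commute modulo $H_i$. Hence $H_i$ contains the commutator $c_j$ of $a_i^{p^j}$ and $b_i^{p^j}$. Since $p^{-2j}\log c_j\to[\log a_i,\log b_i]$, we get $[\log a,\log b]\in\mathfrak h_{k+1}$. Taking closures proves the claim.

Thus $\mathfrak h_{0,i}$ is a solvable Lie algebra for almost all $i$. It also contains $\log S_i$ for almost all $i$, because $\log s=\frac1m\log s^m\in\mathfrak h_0$ for every $s\in\prod_\omega S_i$. In characteristic zero, a solvable Lie algebra of derivations of a field, of rank at most $n$ over that field, has derived length at most $2n$ [MP]. The Campbell–Hausdorff formula transfers this bound to $\langle S_i\rangle$. ∎

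## 3. Schottky subgroups and small subgroups

The degrees of our generators are not bounded, so their intersection numbers lie in non-archimedean ordered fields. In this section $\mathbf F$ is any real closed field.

**Definition 2** (compare [BH]). A *Lorentzian cone of degree $n$* is a convex cone $\mathcal N$ spanning an $\mathbf F$-vector space, with a symmetric $n$-linear form written as a product, such that:

1. products of elements of $\mathcal N$ are non-negative;
2. some $L\in\mathcal N$ is *big*, meaning $L^n>0$;
3. if $T$ is a product of $n-2$ elements of $\mathcal N$, the form $x\mapsto x^2T$ is not positive definite on any plane.

The main example is the cone $\mathcal N(X)$ of nef classes on all smooth projective models of a variety $X$, identified under pull-back. Condition 3 is the Hodge index theorem, and $\mathrm{Bir}(X)$ acts on this cone.

Let $G$ act linearly, preserving $\mathcal N$ and the form. For $L$ big, put
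$$\deg_k^L(g)=(gL)^kL^{n-k}/L^n,\qquad \deg^L=\deg_1^L .$$
The superscript is omitted when $L$ is understood.

**Definition 3.** The group $G$ is *small* if, for every finite $S\subset G$ and rational $\varepsilon>0$, some big $L$ satisfies $\deg^L(s)<1+\varepsilon$ for all $s\in S$.

Elements $z_1,\dots,z_4$ form a *Schottky quadruple* if there are a big $L$, an integer $0<r<n$, and scalars $\Lambda$ and $0<\theta<\frac12$ such that
$$\deg(s)<\Lambda,\qquad \deg_{r+1}(s)<\theta^{2n}\Lambda^{r+1},\qquad \deg_r(st)>2^{(n+1)^2}\theta\Lambda^{2r}\tag{1}$$
for all $s=z_i^{\pm1}$ and $t=z_j^{\pm1}$ with $i\ne j$.

The goal of this section is the following dichotomy.

**Proposition 3.** *A strongly non-solvable group acting on a Lorentzian cone contains either a Schottky quadruple or a small, finitely generated, strongly non-solvable subgroup.*

Write $x\preceq y$ if $xT\le yT$ for all products $T$ of $n-1$ elements of $\mathcal N$. We begin with the Khovanskii–Teissier inequality and its reverse form, known from work of Lehmann–Xiao and Dang; see [JL].

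**Lemma 1.** *Let $B$ be big and let $A,A_i,C_j\in\mathcal N$. The sequence $A^kB^{n-k}$ is log-concave, and for $k+l\le n$,*
$$B^n\cdot(A_1\cdots A_kC_1\cdots C_lB^{n-k-l})\le2^{kl}(A_1\cdots A_kB^{n-k})(C_1\cdots C_lB^{n-l}).$$

*Proof.* Adding $tB$ to each class and letting $t\to0$, we may assume all products positive. A form $q$ as in condition 3 with $q(B,B)>0$ is negative semi-definite on $B^\perp$. Decomposing along $B$ and $B^\perp$ and using Cauchy–Schwarz gives
$$q(A,A)q(B,B)\le q(A,B)^2,\qquad q(B,B)q(A,C)\le2q(A,B)q(B,C).$$
The first inequality is log-concavity. For $u_{ij}=A_1\cdots A_iC_1\cdots C_jB^{n-i-j}$, the second reads $u_{ij}u_{i+1,j+1}\le2u_{i+1,j}u_{i,j+1}$. Multiply over $0\le i<k$ and $0\le j<l$. ∎

In particular,
$$A\preceq2^n\frac{AB^{n-1}}{B^n}B,\tag{2}$$
$$1\le\deg_{k+1}(g)\le\deg_k(g)\deg(g),\qquad\deg_k(gh)\le2^{n^2}\deg_k(g)\deg_k(h).\tag{3}$$

The *rank* of $x\in\mathcal N$ is the largest $d$ with $x^dH^{n-d}>0$. By (2), it does not depend on the big class $H$. The *flat* of $x$ is the cone $\{y\in\mathcal N:y\preceq Cx\text{ for some }C\}$, and its rank is that of $x$.

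**Lemma 2.** *If $x+y$ and $x$ have the same rank, there is $C$ such that $y(x+tH)^{n-1}\le C(x+tH)^n$ for $0<t\le1$. In particular, $y$ lies in the flat of $x$.*

*Proof.* Let $d$ be the common rank. Products with more than $d$ factors among $x,y$ vanish. So $y(x+tH)^{n-1}=O(t^{n-d})$, while $(x+tH)^n\ge t^{n-d}x^dH^{n-d}$. For the last assertion, apply (2) and let $t\to0$. ∎

Thus every convex subcone lies in the flat of any of its elements of maximal rank. Moreover, the intersection of two distinct flats of rank $d$ lies in a flat of smaller rank.

**Lemma 3.** *For a Schottky quadruple, $\Lambda\ge4$, and $\deg(s_1\cdots s_m)\ge\Lambda^{m/2}$ for every word in the $z_i^{\pm1}$ whose consecutive letters have different indices. In particular, $z_1z_2,\ z_3z_4$ is a free pair.*

*Proof.* Normalize $L^n=1$. By (1) and (3), we have $\theta^2\Lambda\ge1$ and $\deg(s)\ge\theta\Lambda$ for each letter $s$. For consecutive letters $s,t$, put
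$$A=\theta^2\Lambda\, s^{-1}L,\qquad C=\Lambda^{-1}tL,\qquad P=A+C,\qquad Q=(\theta^2\Lambda)^n\theta^{-2r}.$$
Then $C^kL^{n-k}\le1$ for all $k$. Also
$$A^{n-k}L^k=(\theta^2\Lambda)^n\,\theta^{-2k}\deg_k(s)\Lambda^{-k}\le Q,$$
by the first inequality of (1) if $k\le r$, and by the second if $k>r$. Lemma 1 gives $LP^{n-1}\le2^{n+n^2}Q$. On the other hand, $P^n\ge C^rA^{n-r}\ge2^{(n+1)^2}\theta Q$. By (2), $2\theta L\preceq P$.

Let $g_j=s_1\cdots s_j$ and $f_j=\deg g_j$. Take $s=s_j$ and $t=s_{j+1}$, and multiply by $(g_j^{-1}L)^{n-1}$:
$$2\theta f_j\le\theta^2\Lambda f_{j-1}+\Lambda^{-1}f_{j+1}.$$
Since $f_1\ge\theta\Lambda f_0$, induction gives $f_{j+1}\ge\theta\Lambda f_j\ge\Lambda^{1/2}f_j$. ∎

The next lemma is a converse.

**Lemma 4.** *Let $a,b\in G$, let $L$ be big, let $D\ge2$ be a scalar and $c\ge1$ an integer. Suppose that $a^{\pm1},b^{\pm1}$ have degree at most $D^c$, and that $\deg(w)\ge D^{|w|/c-c}$ for all reduced words $w$ in $a,b$. Then $G$ contains a Schottky quadruple.*

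*Proof.* The real numbers $\delta_k(w)=\inf\{q\in\mathbb Q:\deg_k(w)\le D^q\}$ are subadditive in $w$ up to a constant. Let $w_m$ be the simple random walk on $\langle a,b\rangle$. By Kingman's theorem, $\delta_k(w_m)/m$ converges in probability to a constant $\lambda_k$. We have $\lambda_1>0$, $\lambda_k\le k\lambda_1$ and $\lambda_n=0$.

Let $r$ be minimal with $\lambda_{r+1}<(r+1)\lambda_1$. Choose rationals $\beta>0$ and $\alpha>\lambda_1$ with
$$2n\beta<(r+1)\lambda_1-\lambda_{r+1},\qquad 2r(\alpha-\lambda_1)<\beta.$$
Let $z_1,\dots,z_4$ be independent copies of $w_m$. Each product $st$ in (1) has the law of $w_{2m}$. So (1) holds for $\Lambda=D^{\alpha m}$ and $\theta=D^{-\beta m}$, with probability tending to one. ∎

One more construction is needed. Let $H^n=1$, and let $O\subset\mathbf F$ be a convex subring with maximal ideal $\mathfrak m$. The field $O/\mathfrak m$ is real closed. The classes $x\in\mathcal N$ with $xH^{n-1}\in O$ span an $O$-module, on which the form is $O$-valued by (2). Tensoring with $O/\mathfrak m$ gives a Lorentzian cone, the *reduction at $(H,O)$*. Strict inequalities in the reduction lift to $\mathcal N$.

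*Proof of Proposition 3.* We use induction on $n$. For $n=1$ every group is small. We may assume $G=\langle S\rangle$ with $S$ finite. Choose a big $H_0$ and put $H=\sum_{|w|\le n}wH_0$, the sum being over words in $S$. Normalize $H^n=1$, measure degrees with $H$, and set $D=2\max_{s\in S}\deg(s)$.

**Case 1.** *There is an integer $c$ with $\deg(g)\le D^c$ for all $g\in G$.*

We first show that $D$ is bounded by an integer. Write $\lesssim$ for an inequality up to an integer factor. Put $\rho=D^{1/(2n+2)}$ and $M_j=\sum_{|w|\le j}\rho^{-|w|}wH_0$. Then
$$M_{j+1}=H_0+\rho^{-1}\sum_{s\in S}sM_j,\qquad M_n\preceq H\preceq\rho^nM_n.$$
Since $wH_0\lesssim D^cH$, we have $M_{k+1}\lesssim M_k$ for some $k>n$.

Consider the reduction at $M_k$, with the form rescaled, and at the convex hull of $\mathbb Z$. There, $M_j$ and $M_{j+1}$ have the same rank for some $j\le n$. Lifting the inequality of Lemma 2 and using (2), we find an integer $C$ with
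$$M_{j+1}\preceq C(M_j+tM_k)\quad\text{for all rational }0<t\le1.$$
The recursion and $M_{k+1}\lesssim M_k$ give the same bound for $M_{j+2},\dots,M_k$, with a larger $C$ independent of $t$. Taking $t=1/(2C)$ yields $M_k\lesssim M_j$. Hence $sH\preceq\rho^{n+1}M_{n+1}\lesssim\rho^{n+1}H$ for $s\in S$. So $D\lesssim D^{1/2}$, as required.

Now the numbers $L^n$, for $L$ in the convex hull of $GH$, lie between $1$ and a fixed integer. Given a rational $\varepsilon>0$, choose $L$ in this hull for which $L^n$ is maximal up to a factor $1+\varepsilon$. Comparison with $(L+gL)/2$ gives
$$\sum_k\binom nk\deg_k^L(g)\le2^n(1+\varepsilon).$$
All degrees are at least $1$, so $\deg^L(g)\le1+2^n\varepsilon$. Thus $G$ is small.

Assume from now on that Case 1 does not hold. Let $O\subset\mathbf F^\omega$ be the convex subring generated by $D$, and let $\mathcal N'$ be the reduction of $\mathcal N^\omega$ at $(H,O)$. The group $G$ acts on $\mathcal N'$. Smallness and Schottky quadruples pass from $\mathcal N'$ to $\mathcal N$, by lifting and Łoś's theorem.

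**Case 2.** *A subgroup of finite index preserves the flat $F$ of some $\xi\in\mathcal N'$ of rank $0<d<n$.*

Normalize $\xi^dH^{n-d}=1$. We claim that, for $x_i\in F$ and $y_j\in\mathcal N'$,
$$x_1\cdots x_dy_1\cdots y_{n-d}=(x_1\cdots x_dH^{n-d})\,(\xi^dy_1\cdots y_{n-d}).\tag{4}$$
Fix all factors except one $x_i$ and one $y_j$. The resulting bilinear form $q$ vanishes on $F\times F$. If $q(x,y)q(x',y')\ne q(x,y')q(x',y)$ with $x,x'\in F$, then $q$ has signature $(2,2)$ on the span of $x,x',y,y'$, contradicting condition 3. Therefore, when all products are positive, changing one $x_i$ multiplies the product by a factor independent of the $y_j$. This gives (4). The general case follows by adding $t\xi$ and $tH$ and letting $t\to0$.

The two factors in (4) make $F$ and $\mathcal N'$ into Lorentzian cones of degrees $d$ and $n-d$. By (4), the stabilizer of $F$ multiplies these two forms by inverse characters. Pass to their kernel, and apply the induction hypothesis to the two cones in turn. We obtain a finitely generated, strongly non-solvable subgroup $G_1$ which, for each of the two cones, is either small or contained in the free group given by Lemma 3.

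We now rescale. Let $x$ and $y$ be big in the two cones, and put $L=tx+y$. Expanding with (4),
$$\deg^L(g)\longrightarrow\frac dn\deg^x(g)+\frac{n-d}n\deg^y(g)\qquad(t\to\infty).$$
All terms of the expansion are non-negative. Hence, for large $t$, $\deg^L(g)$ is at least half this limit for all $g$ simultaneously.

If $G_1$ is small for both cones, it is therefore small for $\mathcal N'$. Otherwise $G_1$ is free, and we choose a free pair $a,b\in G_1$. On a cone with a Schottky quadruple, use the class of that quadruple. On the other cone, if any, use a class for which $a^{\pm1},b^{\pm1}$ have degree at most $2$. Finitely generated subgroups of free groups are undistorted. So Lemma 3 shows that $L$ satisfies the hypotheses of Lemma 4, the scalar being the largest $\Lambda$ involved. This gives a Schottky quadruple.

**Case 3.** *No subgroup of finite index preserves such a flat.*

*Claim.* Given finitely many $\xi_j\in\mathcal N'$ of positive rank and flats $W_j$ of rank less than $n$, some $u\in G$ satisfies $u^{\pm1}\xi_j\notin W_j$ for all $j$.

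Let $m$ be a finitely additive limit of Cesàro averages of the random walk driven by $S$. It is stationary and invariant under inversion. Fix $\xi$ of positive rank and put $\nu(W)=m\{u:u\xi\in W\}$. It suffices to show that $\nu$ vanishes on flats of rank less than $n$.

Otherwise, let $d$ be the least rank of a flat of positive measure, so $0<d<n$. Distinct flats of rank $d$ meet in null sets. Hence the maximum of $\nu$ on these flats is attained, by finitely many of them. By stationarity, $G$ permutes these finitely many flats. This contradiction proves the claim.

For $\gamma\in G^\omega$, let $\xi(\gamma)\in\mathcal N'$ be the class of $\gamma H/\deg\gamma$. Its rank is positive. It is less than $n$ when $\deg\gamma\notin O$, and such $\gamma$ exist because Case 1 fails. Let $r$ be the least of these ranks. Write $\asymp$ for equality up to a unit of $O$. Then
$$\deg_r(\gamma)\asymp\deg(\gamma)^r\quad\text{for all }\gamma\in G^\omega.\tag{5}$$

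The functional $x\mapsto(\gamma x)H^{n-1}/\deg\gamma$ descends to $\mathcal N'$. By (2), it is positive on big classes, so its zeros lie in a flat of rank less than $n$. By the claim, for finitely many pairs $(\gamma,\gamma')$ there is a single $u\in G$ with
$$\deg(\gamma u^{\pm1}\gamma')\asymp\deg\gamma\,\deg\gamma'.\tag{6}$$

Choose $\gamma$ with $\xi(\gamma)$ of rank $r$. Choose $\alpha=\gamma u\gamma^{-1}$ with $\deg\alpha^{\pm1}\asymp\deg\gamma\,\deg\gamma^{-1}$. By (3), $\deg_{r+1}(\alpha^{\pm1})/\deg(\alpha)^{r+1}\in\mathfrak m$.

Using (6), choose successively conjugates $z_1,\dots,z_4$ of $\alpha$ by elements of $G$ such that $\deg(z_i^{\pm1}z_j^{\pm1})\asymp\deg(\alpha)^2$ for $i\ne j$. By (5), they satisfy (1) with $\Lambda=D^k\deg\alpha$ and $\theta=D^{-l}$, for suitable integers $k,l$. Łoś's theorem gives a Schottky quadruple in $G$. ∎

## 4. Groups generated by almost isometries

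This section establishes the discreteness statement that we need.

**Proposition 4.** *For every $n$ there are $\varepsilon>0$ and an integer $\rho$ with the following property. Let $X$ be rationally connected of dimension $n$, let $L\in\mathcal N(X)$ be big, and let $S\subset\mathrm{Bir}(X)$ be a finite set with $\deg^L(s)<1+\varepsilon$ for all $s\in S$. Then one of the following holds:*

1. *$\langle S\rangle$ preserves a fibration $X\dashrightarrow Z$ with rationally connected general fibres and $0<\dim Z<n$;*
2. *$\langle S\rangle$ acts by isomorphisms in codimension one on a $\mathbb Q$-factorial klt projective model of Picard number at most $\rho$.*

### 4.1. Results from birational geometry

Divisors have rational coefficients, and $\sim$ denotes $\mathbb Q$-linear equivalence. Prime divisors on models are identified with their valuations $v$. We write $v(D)$ for the coefficient of $v$ in the pull-back of $D$, and $A_{Y,\Delta}(v)$ for the log discrepancy. Put
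$$\sigma_v(D)=\inf\{v(D'):0\le D'\sim D\}.$$

Let $Y\dashrightarrow V$ be a birational contraction to a $\mathbb Q$-factorial variety, and let $D_V$ be the push-forward of $D$. The number $v(D)-v(D_V)$ depends only on the class of $D$. Hence
$$v(D)-v(D_V)\le\sigma_v(D).\tag{7}$$
For $D=K_Y+\Delta$, this number equals $A_{V,\Delta_V}(v)-A_{Y,\Delta}(v)$. Geometric generic fibres will be treated as complex varieties, since their ground fields are isomorphic to $\mathbb C$.

We use three results of [BCHM].

- A klt pair with $\Delta$ big and $K+\Delta$ pseudo-effective over a base has a $\mathbb Q$-factorial minimal model over that base, on which $K+\Delta$ is relatively semiample.
- Pseudo-effective thresholds are rational along rational segments of klt boundaries containing a fixed ample divisor.
- Any finite set of exceptional divisors of log discrepancy at most $1$ over a klt pair can be extracted by a $\mathbb Q$-factorial model having no other exceptional divisor.

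Next, let $(V,\Delta)$ be a projective $\epsilon$-lc pair of dimension $d$. Let $f:V\to Z$ be a contraction with $K_V+\Delta\sim f^*P$ and $-K_V$ big over $Z$. Write $v|w$ when $v$ restricts to a multiple $e_vw$ of a divisorial valuation $w$ of $Z$.

**(B1)** Put $b(w)=\inf_{v|w}A_{V,\Delta}(v)/e_v$. On every sufficiently high resolution $\pi:Z'\to Z$, one has $\pi^*P=K_{Z'}+B'+M'$ with $M'$ nef and $A_{Z',B'}=b$ [Am]. Moreover $b\ge\delta$, where $\delta>0$ depends only on $d,\epsilon$ [Bi3, Theorem 1.1].

**(B2)** Suppose $H_Z$ is very ample on $Z$, with $H_Z^{\dim Z}\le r$ and $H_Z-P$ ample. Then $V$, together with the components of $\Delta$ of coefficient at least $\frac12$, lies in a bounded family depending only on $d,r,\epsilon$ [Bi2, Theorem 1.3].

Call $(V,\Delta)$ *$r$-bounded* if it is $\frac1r$-lc and some very ample $H$ has $H^d\le r$ and $H-(K_V+\Delta)$ ample. A pair as in (B2) is $r'$-bounded for some $r'=r'(d,r,\epsilon)$. Indeed, apply (B2) after adding to $\Delta$ half the pull-back of a general member of $|H_Z|$. This gives a very ample $H$ of bounded degree with $H-f^*H_Z$ globally generated, and $2H$ works.

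**(B3)** There is $c=c(d,r)\geq1$ such that, if $(V,\Delta)$ is $r$-bounded, then $v(E)\le cA_{V,\Delta}(v)$ for all $v$ and all $\mathbb Q$-Cartier $E\ge0$ with $H+\Delta-E$ pseudo-effective. This is [Bi2, Theorem 1.4] with $f=\mathrm{id}$.

### 4.2. Positive curves

A *curve* on $X$ will mean the geometric generic member of a covering family. That is, it is a smooth projective curve $C$ over an algebraically closed extension $\Omega$ of $\mathbb C$, with a non-constant map to $X_\Omega$ that dominates $X$.

A smooth projective model is *adapted* to $C$ if the image of $C$ contains no point of codimension at least two. All sufficiently high models are adapted: only finitely many divisors of the total space of the family map to codimension at least two, and each induces a divisorial valuation of $X$. The integer $K\cdot C$ is computed on any adapted model.

Call $C$ *positive* if $K_Z\cdot C<0$ for every dominant map $X\dashrightarrow Z$ that does not contract $C$. A non-contracted image of a positive curve is positive.

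For a set $\mathcal C$ of curves, the functions constant on each of them form a subfield $k(\mathcal C)$, which is algebraically closed in $\mathbb C(X)$. Call $\mathcal C$ *connecting* if $k(\mathcal C)=\mathbb C$.

**Lemma 5.** *If the curves of $\mathcal C$ are positive, the fibration $X\dashrightarrow Z$ defined by $k(\mathcal C)$ has rationally connected general fibres.*

*Proof.* Otherwise, the relative maximal rationally connected quotient $Z'\to Z$ has positive-dimensional fibres with pseudo-effective canonical class [GHS], [BDPP]. Some $C\in\mathcal C$ is not contracted in $Z'$. It is a covering curve of the generic fibre, so $K_{Z'}\cdot C\ge0$, a contradiction. ∎

**Lemma 6.** *There is $T=T(n)$ with the following property. Let $Y$ be smooth projective of dimension $n$, and let $L$ be ample with $K_Y+L$ pseudo-effective but not big. Then some positive curve $C$ satisfies $(K+L)\cdot C=0$ and $L\cdot C\le T$.*

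*Proof.* Take a general $\Delta\sim L$ with $(Y,\Delta)$ terminal. Pass to a minimal model, and then to the geometric generic fibre of its semiample fibration. This fibre is terminal of positive dimension, and on it $K+\Delta\sim0$ with $\Delta$ big.

Take a small $\mathbb Q$-factorialization, run a $K$-minimal model program, and pass to the geometric generic fibre of the Mori fibration. Repeating this, we reach a $\mathbb Q$-factorial terminal Fano variety $F$ of Picard number one.

Each step is a birational contraction or a passage to a generic fibre. So there is a flat map $\iota:F^\circ\to Y$, where $F^\circ$ is a smooth open subset of $F$ with complement of codimension at least two. We have $\iota^*(K_Y+L)\sim0$. The kernel $\mathcal T$ of the surjection $\iota^*\Omega_Y\to\Omega_{F^\circ}$ is an iterated extension of trivial bundles.

The varieties $F$ form a bounded family [Bi1]. Let $C\subset F^\circ$ be a generic complete intersection curve of bounded degree. Then $Y$ is adapted to $C$, and $L\cdot C=-K_Y\cdot C=-K_F\cdot C$ is bounded.

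Suppose $Y\dashrightarrow Z$ does not contract $C$, and let $q=\dim Z$. The pull-back of $K_Z$ maps into $\iota^*\Omega^q_Y$, but not into $\bigwedge^q\mathcal T$. It therefore gives a reflexive subsheaf $\mathcal A\subset\Omega_F^{[p]}$ of rank one, with $p\ge1$.

If $\mathcal A$ were ample, Bogomolov–Sommese vanishing [GKKP, Theorem 7.2] would force $p=\dim F$, which is impossible since $F$ is Fano. If $\mathcal A$ were numerically trivial, it would be torsion. The associated cyclic cover would be a klt Fano variety with a non-zero reflexive $p$-form, contrary to [GKKP, Theorem 5.1]. Hence $K_Z\cdot C<0$. ∎

### 4.3. Bounded models

The next lemma says that a pair which is nearly Calabi–Yau along connecting curves has a bounded model, with almost the same discrepancies as its minimal model.

**Lemma 7.** *Given $d$ and $\epsilon>0$, there is $r$ such that for every $0<\lambda<1$ there is $\eta>0$ with the following property.*

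*Let $Y$ be smooth projective of dimension $d$, with $(Y,B)$ $\epsilon$-lc, $M$ nef and $D=K_Y+B+M$ big. Let $\mathcal C$ be a finite connecting set of positive curves, to which $Y$ is adapted, with $D\cdot C\le\eta$ for all $C\in\mathcal C$. Put $a(v)=A_{Y,B}(v)+\sigma_v(D)$. Then there is a birational contraction $Y\dashrightarrow V$, with $V$ projective and $\mathbb Q$-factorial, such that:*

1. *some very ample $H$ on $V$ has $H^d\le r$ and $H-D_V$ ample;*
2. *each prime divisor $v$ of $V$ has $\sigma_v(D)=0$ or meets a curve of $\mathcal C$ on $Y$;*
3. *$A_{Y,B}(v)+v(D)-v(D_V)\ge(1-\lambda)a(v)$ for all $v$.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. Put $\mu=\lambda/4$. The number $\eta\le\frac14$ will be decreased as we proceed. A prime divisor of $Y$ satisfying the condition in 2 is called *allowed*.

*Step 1: lowering the boundary.* Write $D\sim H_Y+F$ with $H_Y$ ample and $F\ge0$. Choose a small rational $0<s\le\mu$, and then a general effective $M'\sim M+sH_Y$. The divisor $\Delta=B+sF+M'$ satisfies
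$$K_Y+\Delta\sim(1+s)D,\qquad A_{Y,\Delta}\ge(1-\mu)A_{Y,B}.$$

Let $\Delta_t$ be obtained from $\Delta$ by multiplying by $t$ the coefficients of the components that meet a curve of $\mathcal C$. These include the components of $M'$. For $C\in\mathcal C$ and $0\le t\le1$,
$$(K_Y+\Delta_t)\cdot C=t(K_Y+\Delta)\cdot C+(1-t)K_Y\cdot C\le2\eta-(1-t).$$
So the least $\tau$ with $K_Y+\Delta_\tau$ pseudo-effective is a rational number in $[1-2\eta,1)$.

Let $Y'$ be a minimal model of $(Y,\Delta_\tau)$. Its log canonical class is the pull-back of an ample $P$ under a contraction $Y'\to Z_0$, with $\dim Z_0<d$. Put $\sigma'_v=\sigma_v(K_Y+\Delta_\tau)$. The log discrepancies of the minimal model are $A_1(v)=A_{Y,\Delta_\tau}(v)+\sigma'_v$. Since
$$(1+s)\sigma_v(D)\le\sigma'_v+v(\Delta-\Delta_\tau),$$
we have $A_1\ge(1-\mu)a\geq\epsilon/2$, and every prime divisor of $Y'$ is allowed. Moreover, summing over the prime divisors of $Y$,
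$$P\cdot C+\sum_v\sigma'_v\,(v\cdot C)=(K_Y+\Delta_\tau)\cdot C\le2\eta.\tag{8}$$

*Step 2: the base.* Apply (B1) to $Y'\to Z_0$, and let $b\ge\delta$ be the resulting function, with $\delta<1$ rational. Assume $4\eta\le\delta$. Choose a resolution $\pi:Z\to Z_0$ with $\pi^*P=K_Z+B'+M_Z$ as in (B1). We take it adapted to the non-contracted curves of $\mathcal C$, and such that $B'$ and the exceptional locus have simple normal crossings.

Define a $\pi$-exceptional divisor $\Theta=\sum\theta_ww\geq0$ as follows.

- If $w$ meets one of these curves, then $\theta_w$ is the minimum of $\sigma'_v/e_v$ over the prime divisors $v|w$ of $Y$ that meet a curve of $\mathcal C$. Such $v$ exist because $Y$ is adapted, and $\theta_w\le2\eta$ by (8).
- Otherwise, $\theta_w=b(w)-\delta/2>0$.

The coefficients of $B_Z=B'+\Theta$ are at most $1-\delta/2$. They are also non-negative. In the first case above, a minimizing $v$ gives $b(w)-\theta_w\le A_{Y,\Delta_\tau}(v)/e_v\le1$. For non-exceptional $w$, a divisor of $Y'$ over $w$ gives $b(w)\le1$.

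The divisor $D_Z=K_Z+B_Z+M_Z=\pi^*P+\Theta$ is big. We have $\sigma_w(D_Z)=w(\Theta)$, so $A_{Z,B_Z}(w)+\sigma_w(D_Z)=b(w)$. Since $w\cdot C=\sum_{v|w}e_v(v\cdot C)$, inequality (8) gives $D_Z\cdot C\le2\eta$. The non-contracted curves are positive and connecting on $Z$.

For small $\eta$, the induction hypothesis with parameters $\delta/2$ and $\mu$ gives a contraction $Z\dashrightarrow U$. On a common resolution, put $\Phi=(D_Z)_U-P$. Property 3 says that $w(\Phi)\le\mu b(w)$ for all $w$. Hence
$$A_2(v):=A_1(v)-v(\Phi)\ge(1-\mu)A_1(v)\ge(1-\mu)^2a(v)\geq\epsilon/2.$$
For a prime divisor $w$ of $U$, we have $w(\Phi)=w(\Theta)$.

*Step 3: lifting the model.* Call a prime divisor *good* if it is an allowed divisor of $Y$ with $A_2(v)=A_{Y,\Delta_\tau}(v)$. All divisors of $Y'$ with $v(\Phi)=0$ are good, including the horizontal ones.

Over each prime divisor $w$ of $U$ there is a good divisor. If $w$ is a divisor of $Z_0$, take a divisor of $Y'$ over it. Otherwise, property 2 shows that $w$ meets one of the curves, and we take a $v$ realizing $\theta_w$.

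Take a sufficiently high log resolution $W$ of the data, mapping to $Y$, $Y'$, $Z$ and $U$. Put $\Delta_W=\sum_v(1-A_2(v))v$. Then $K_W+\Delta_W$ is equivalent to the pull-back of $(D_Z)_U$. Choose $E\ge0$, supported exactly on the finitely many divisors of $W$ that are not good, such that their coefficients in $\Delta_W+E$ lie in $(0,1)$. The pair $(W,\Delta_W+E)$ is klt. Its boundary is big, because its support contains the pull-back of $M'$. Let $V$ be a minimal model of this pair over $U$. Then $E_V$ is semiample over $U$.

A section of a multiple of $E$ over an open subset of $U$ is a function with no pole along good divisors. It is constant on the generic fibre of $Y'\to Z_0$, so it comes from $U$. It has no pole along divisors of that open subset, so it is regular. Semiampleness then forces $E_V=0$.

Thus all divisors of $V$ are good, and $Y\dashrightarrow V$ is a contraction satisfying 2. The pair $(V,(\Delta_\tau)_V)$ has log discrepancies $A_2$, its boundary is big, and its log canonical class is the pull-back of $(D_Z)_U$. By (B2), it is $r'$-bounded, with $r'$ depending only on $d,\epsilon$. Let $H$ be the corresponding very ample divisor.

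*Step 4: restoring the boundary.* We have $\Delta-\Delta_\tau\le4\eta\Delta_\tau$. By (B3), $A_{V,\Delta_V}\ge(1-4c\eta)A_2\ge(1-\mu)^3a$ for small $\eta$. The left side of 3 is at least $A_{V,\Delta_V}(v)/(1+s)$, which proves 3.

By the cone theorem, $K_V+(\Delta_{2\tau-1})_V+2dH$ is nef. Since $\Delta=2\Delta_\tau-\Delta_{2\tau-1}$, the divisor $(2d+2)H-(1+s)D_V$ is ample. So 1 holds for $(2d+2)H$. ∎

*Proof of Proposition 4.* By Diskant's inequality [BFJ, Theorem F], if $\deg^L(s)$ is close to $1$, then $L-t\,sL$ is pseudo-effective for some $t$ close to $1$, uniformly in dimension $n$. Changing notation, we may thus assume that $(1+\varepsilon)L-sL$ is big for all $s\in S$, where $\varepsilon$ is a small rational number. This condition is open, so we may take $L$ rational and ample on a smooth model. Rescale $L$ so that $K+L$ is pseudo-effective but not big. Let $C$ be given by Lemma 6.

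The fields $k_j=k(S^jC)$ decrease and differ from $\mathbb C(X)$. Moreover, $k_{j+1}$ is the intersection of the $S$-translates of $k_j$. If $k_n\ne\mathbb C$, counting transcendence degrees gives $k_j=k_{j+1}$ for some $j<n$. This field is invariant, and Lemma 5 gives conclusion 1.

Suppose then that $\mathcal C=S^nC$ is connecting. On a sufficiently high adapted model $Y$, put $M=(1+\varepsilon)L$ and $D=K_Y+M$. The divisor $D$ is big, and its degree on the curves of $\mathcal C$ is at most $((1+\varepsilon)^{n+1}-1)T$. Let $\lambda\le\frac12$ be a number to be chosen later. For small $\varepsilon$, Lemma 7 with $B=0$ gives a model $V$ and a divisor $H$, with $r\geq4$ independent of $\lambda$. Put
$$A(v)=A_{Y,0}(v)+v(D)-v(D_V).$$
Then $A\ge(1-\lambda)a$, and $A=1$ on the prime divisors of $V$. Neither $A$ nor $a$ changes if $Y$ is replaced by a higher model.

Choose a general effective $\Delta\sim M$ with $v(\Delta)\le A_{Y,0}(v)/4$ for all $v$. Then $A_{V,\Delta_V}(v)=A(v)-v(\Delta)\ge\frac14$, so $(V,\Delta_V)$ is $r$-bounded. By (B3), (7) and $\sigma_v(M)=0$, we get
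$$v(M_V)-v(M)\le cA(v),\qquad v(M_1)\le cA(v)\quad\text{whenever }0\le M_1\sim M.\tag{9}$$

*Claim 1.* $(1-c\varepsilon)A(sv)\le\big((1-\lambda)^{-1}+3c\varepsilon\big)A(v)$ for all $s\in S$ and all $v$.

Put $M'=s^{-1}M$ and $V'=s^{-1}V$, and replace $Y$ by a common resolution. Choose effective divisors $E\sim(1+\varepsilon)M'-M$ and $E'\sim(1+\varepsilon)M-M'$. Since $E+(1+\varepsilon)E'\sim(2\varepsilon+\varepsilon^2)M$, inequality (9) gives $v(E)\le3c\varepsilon A(v)$. Put $D'=K_Y+(1+\varepsilon)M'\sim D+E$. Using (9) transported by $s$, and then (7),
$$(1-c\varepsilon)A(sv)\le A_{Y,0}(v)+v(D')-v(D'_{V'})\le A_{Y,0}(v)+\sigma_v(D')\le a(v)+v(E).$$
The claim follows.

*Claim 2.* There are $c_1>0$ and $\rho$, depending only on $n$, such that any finite set of exceptional divisors over $V$ with $A\le1+c_1$ can be extracted by a $\mathbb Q$-factorial klt model of Picard number at most $\rho$.

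Some $G\in|rH|$ contains the singular locus of $V$. To find it, project $V$ finitely and birationally onto a hypersurface, and use a partial derivative of its equation. Put $E=\Delta_V+G/r$.

If $v$ is exceptional and $A(v)\le\frac32$, then $v(E)\ge1/r$. This is clear if its centre lies in the singular locus. Otherwise $A_{V,0}(v)\ge2$, so $v(\Delta_V)\ge\frac12$.

By (B3), the pair $(V,\Delta_V+E/2c)$ is $\frac18$-lc. Exceptional divisors with $A\le1+c_1$, where $c_1=1/(2cr)$, have log discrepancy at most $1$ for this pair, so they can be extracted. By the cone theorem, $K_V+2nH$ is nef, and hence $(2n+3)H-(K_V+\Delta_V+E/2c)$ is ample. Applying (B2) to the extraction morphisms proves the claim.

In particular, fewer than $\rho$ exceptional divisors satisfy $A\le1+c_1$. Put $q=(1+c_1)^{1/\rho}$. Choose $\lambda$, and then $\varepsilon$, so small that Claim 1 gives $A(sv)\le qA(v)$. One of the intervals $(q^j,q^{j+1}]$, with $0\le j<\rho$, contains no value of $A$. The set $\{v:A(v)\le q^j\}$ is therefore invariant under $S$. By Claim 2, it is the set of prime divisors of a model as in conclusion 2. ∎

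## 5. Proof of Proposition 1 and of Theorem C

We start with the linear case.

**Lemma 8.** *Every strongly non-solvable subgroup of $\mathrm{GL}_m(\mathbb C)^\omega$ contains a stable free pair.*

*Proof.* We may assume that the subgroup is generated by a finite set, represented by sets $S_i$. Virtually solvable subgroups of $\mathrm{GL}_m(\mathbb C)$ have solvable subgroups whose index and derived length are bounded in terms of $m$ [W, Chapters 3 and 10]. Hence $\langle S_i\rangle$ is not virtually solvable for almost all $i$. By [Br], $S_i^N$ then contains a free pair, with $N$ depending only on $m$. There are finitely many pairs of words of that length, so one pair works for almost all $i$. ∎

Stable free pairs lift along ultraproducts of homomorphisms. Given such a homomorphism on a strongly non-solvable group, we may therefore pass to the image or to the kernel, whichever is strongly non-solvable.

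*Proof of Proposition 1.* Let $G$ be the subgroup in question. Suppose first that the $X_i$ are rationally connected of dimension $n$. We use induction on $n$, the case $n=0$ being empty.

Apply Proposition 3 to the cone $\prod_\omega\mathcal N(X_i)$ over $\mathbb R^\omega$. A Schottky quadruple satisfies (1) in $\mathcal N(X_i)$ for almost all $i$, so Lemma 3 gives a stable free pair. We may thus assume that $G$ is finitely generated and small. Then Proposition 4 applies to its generators for almost all $i$.

Suppose that conclusion 1 holds for almost all $i$, with bases $Z_i$ and geometric generic fibres $Y_i$. Then $G$ maps to $\prod_\omega\mathrm{Bir}(Z_i)$, with kernel contained in $\prod_\omega\mathrm{Bir}(Y_i)$. The induction hypothesis applies to the image or to the kernel.

Suppose that conclusion 2 holds, with models $V_i$. These are klt and rationally connected, so their Picard groups are finitely generated, of rank at most $\rho$. By Lemma 8, we may replace $G$ by the kernel of its action on the spaces $\mathrm{Pic}(V_i)\otimes\mathbb Q$. An isomorphism in codimension one that fixes an ample class is regular. Hence $G\subset\prod_\omega\mathbf A_i$, where $\mathbf A_i\subset\mathrm{Aut}(V_i)$ is a linear algebraic group.

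A torus acting faithfully on $V_i$ has dimension at most $n$. So the semisimple quotient of $\mathrm{Lie}\,\mathbf A_i$ has bounded dimension. Applying Lemma 8 to the action on this quotient, we may assume that the identity component $\mathbf A_i^\circ$ is solvable. Its derived length is at most $2n$ by [MP].

By the Borel–Serre lemma, $\mathbf A_i$ is the product of $\mathbf A_i^\circ$ and a finite subgroup. That finite subgroup has an abelian subgroup of index bounded in terms of $n$ [PS1], [Bi1]. So $\prod_\omega\mathbf A_i$ is virtually solvable, a contradiction. This completes the induction.

Finally, suppose that all $X_i$ equal $X$. The group $\mathrm{Bir}(X)$ preserves the maximal rationally connected fibration $X\dashrightarrow Z$. By the case just treated, we may assume $G\subset\mathrm{Bir}(Z)^\omega$. The variety $Z$ is not uniruled [GHS]. It therefore has a $\mathbb Q$-factorial projective model on which all birational self-maps are isomorphisms in codimension one [PS2, §4].

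The kernel of the action on the numerical divisor classes of this model is an algebraic group of automorphisms with finitely many components. Its identity component is an abelian variety, because $Z$ is not uniruled. So this kernel is virtually abelian, and Lemma 8 finishes the proof. ∎

*Proof of Theorem C.* If the theorem fails, there are $X_i$ and $f_i,g_i\in\mathrm{Bir}(X_i)$ satisfying no non-trivial relation of length at most $i$, such that no two words of length at most $i$ form a free pair. The elements $(f_i),(g_i)$ generate a non-abelian free subgroup of $\prod_\omega\mathrm{Bir}(X_i)$. By Proposition 1, two fixed words in $f_i,g_i$ form a free pair for almost all $i$. This contradiction proves the theorem. ∎
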